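\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{natbib}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\defeq}{\stackrel{\text{def}}{=}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\GO}{\mathrm{GO}}
\newcommand{\HO}{\mathrm{HO}}
\newcommand{\LSS}{\mathrm{LSS}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\ba}{\bar a}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
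\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bGam}{\mathbf{\Gamma}}
\newcommand{\sketchq}{\mathsf{SketchQuartic}}
\newcommand{\aux}{\mathsf{AuxSolve}}
\newcommand{\cut}{\mathsf{Cut}}
\newcommand{\sample}{\mathsf{Sample}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Minimizing structured convex quartics\\ in nearly the time of one Newton step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized method for minimizing \emph{structured convex quartics}, that is, convex functions
\[
f(x) = c^\top x + x^\top \bG x + \bT[x,x,x] + \frac{1}{24}\norm{\bA x}_4^4
\]
in which $\bA\in\reals^{n\times d}$ has full column rank. The method of Bullins (2018) needs about $n^{1/5}$ gradients and linear system solves, and later work reduced the factor to $d^{1/5}$ for $\ell_4$-regression. When linear systems are solved by matrix inversion, we remove this factor altogether. Up to logarithms, a high-accuracy minimizer costs one gradient, one constant-factor approximation of the Hessian, and one $d\times d$ inversion. In particular, $\ell_4$-regression takes time $\Ot((\nnz(\bA)+d^\omega)\log(1/\eps))$. This is the standard bound for least squares, and it holds for every shape and sparsity pattern of $\bA$ and every value of the matrix multiplication exponent $\omega$. The same bound holds for $\ell_p$-regression with $2\le p\le4$. We also show that the Hessian term cannot be dropped for general structured quartics unless the corresponding linear systems can be solved in input-sparsity time.
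\end{abstract}

\section{Introduction}
We study the cost of computing, to high accuracy, the minimizer $x^*\in\reals^d$ of a convex function
\begin{equation}\label{eq:form}
f(x) = c^\top x + x^\top \bG x + \bT[x,x,x] + \frac{1}{24}\norm{\bA x}_4^4 .
\end{equation}
Here $c\in\reals^d$, $\bG\in\reals^{d\times d}$, $\bT\in\reals^{d\times d\times d}$, and $\bA\in\reals^{n\times d}$ has rows $a_1,\dots,a_n$ and satisfies $\bA^\top\bA\succ0$. \citet{bullins} named these functions \emph{structured convex quartics} and minimized them to error $\eps$ in time
\begin{equation}\label{eq:old}
O\big(n^{1/5}(\GO+\LSS)\log^{O(1)}(\Zcal/\eps)\big).
\end{equation}
In this bound $\GO=\nnz(c)+\nnz(\bG)+\nnz(\bT)+\nnz(\bA)$ is the cost of a gradient, $\LSS$ is the cost of solving a system in $\nabla^2f(x)+\lambda\bA^\top\bA$, and $\Zcal$ depends on the instance.

The general way to solve such a system is to write down the matrix, or a constant-factor approximation of it, and invert the result in time about $d^\omega$. Accordingly, let $\HO$ be the time needed to compute, for a given $x$ and with probability at least $15/16$, a symmetric matrix $\bP$ with $\nabla^2f(x)\preceq\bP\preceq2\nabla^2f(x)$. A single Newton step then costs about $\GO+\HO+d^\omega$. Our method, $\sketchq$, solves the whole problem at nearly this cost.

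\begin{theorem}\label{thm:main}
Let $f(\cdot)$ be convex and of the form \eqref{eq:form}. Given $\Zcal\ge f(0)-f(x^*)$, $0<\eps\le\Zcal/2$ and $0<\delta<1/2$, $\sketchq$ returns with probability at least $1-\delta$ a point $x$ with
\[ f(x)-f(x^*)\le\eps , \]
and its total computational cost is $\Ot\big((\GO+\HO+d^\omega)\log(\Zcal/\eps)\big)$.
\end{theorem}

The notation $\Ot$ hides powers of $\log(n/\delta)$ and $\log\log(4\Zcal/\eps)$. Computing the Hessian exactly gives $\HO=O(\GO+d^2+\min\{\sum_i\nnz(a_i)^2,\,nd^{\omega-1}\})$. The term $\HO$ disappears from the bound when $\bT=0$, when $f(\cdot)$ stays convex after its quartic term is shrunk by a constant factor, and for $\ell_4$-regression (Corollary~\ref{cor:slack}). The last problem is therefore solved to relative error $\eps$ in time
\begin{equation}\label{eq:l4}
\Ot\big((\nnz(\bA)+d^\omega)\log(1/\eps)\big),
\end{equation}
and so is $\ell_p$-regression for every $2\le p\le4$ (Corollary~\ref{cor:lp}).

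Any further polynomial improvement in general requires progress on linear systems. Theorem~\ref{thm:reduction} reduces every positive definite system with matrix $\bS+\bC^\top\bC$, where $\bS$ may be indefinite, to structured convex quartics of the same size. Lowering $d^\omega$ would thus speed up dense positive definite systems. Deleting $\HO$ for the entire class would solve all systems in $\bS+\bC^\top\bC$ in time about $\nnz(\bC)+d^\omega$, which to our knowledge is open.

Two limitations should be kept in mind. Our method is randomized, and we count exact arithmetic operations. It also reads individual rows of $\bA$ and inverts matrices, so Theorem~\ref{thm:main} does not bound a number of calls to a black-box solver. For special sparse instances in which a solve is much cheaper than an inversion, \eqref{eq:old} can still be the smaller bound.

\subsection{Related work}
For $\ell_p$-regression with fixed $p\ge2$, \citet{akps} introduced iterative refinement and obtained about $n^{(p-2)/(3p-2)}$ linear system solves. \citet{jls} replaced $n$ by $d$ using Lewis weights, and asked whether their methods extend to \eqref{eq:form}. For $p=4$ their running time is about $d^{1/5}(\nnz(\bA)+d^\omega)$. The homotopy method of \citet{bcll} takes time about $\nnz(\bA)(1+d^{1/2}n^{-1/4})+n^{1/4}d^2+d^\omega$ for $p=4$, which is nearly linear for very tall inputs. \citet{gpv} exploit sparse solvers for $p$ near $2$. For $p<2$ the problem can be sparsified to $\Ot(d)$ rows \citep{jlls}, but for $p=4$ a sparsifier may need $\Omega(d^2)$ rows.

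Interior-point methods give nearly linear time for dense and sufficiently tall problems: $nd+d^{2.5}$ for linear programs \citep{bllsssw} and $nd+d^6\sqrt n$ for empirical risk minimization \citep{lptwy}. A recent preprint solves linear programs in matrix multiplication time \citep{truly}. None of these results gives \eqref{eq:l4}. For example, let $n=d^2$, let each row have $d^{1/4}$ nonzero entries, and use the bound $9/4$ on the matrix multiplication exponent \citep{openai}. Then \eqref{eq:l4} is $d^{2.25+o(1)}$, which is the input size up to the $o(1)$. The best of the bounds above for $\ell_4$-regression is $d^{2.45+o(1)}$.

Several of our ingredients are known. The outer loop is iterative refinement, and the two-sided estimate behind it is due, for convex quartics, to \citet{nesterov}. Lewis weights \citep{cp} were used as preconditioners by \citet{jls} and, for quartics, by \citet{dn}. The inner loop follows the divide-and-conquer relaxation method of \citet{chubanov} (see also \citealp{bdj}), which merges two separating hyperplanes into a deeper one. Choosing rows according to their residuals appears in \citet{steinerberger}. Sampling them through a tree of sketches is standard \citep{bllsssw,truly}, and \citet{lsz} sketch the inverse inside an iterative method. Our contribution is a version of Chubanov's recursion that tolerates hyperplanes which cut off the solution, and that ties both the rank of the sketch and the size of the residuals being tested to the level of the recursion.

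\section{Setup}
For $\bM\succeq0$ we write $\norm{v}_\bM\defeq\sqrt{v^\top\bM v}$. A norm without a subscript is the Euclidean or operator norm. Zero rows of $\bA$ are discarded, so $d\le n\le\nnz(\bA)$. The analysis is carried out for a fixed exponent $p\ge2$, on which hidden constants may depend. Theorem~\ref{thm:main} uses $p=4$.

Arithmetic operations, comparisons, powers, and uniform and Gaussian samples have unit cost. We let $\omega\ge2$ be any constant such that $d\times d$ matrices can be multiplied in time $O(d^\omega)$. A Cholesky factor and its inverse then cost $\Ot(d^\omega)$. A subroutine that meets an undefined operation reports failure, so all time bounds hold on every run. We use two standard facts.

\begin{lemma}[\citealp{ds}, Theorem II.13]\label{lem:gauss}
Let $\bGam\in\reals^{s\times m}$ have independent $N(0,1/s)$ entries, and let $t>0$. With probability at least $1-2e^{-t^2/2}$, every $y\in\reals^m$ satisfies
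\[ \big|\norm{\bGam y}-\norm{y}\big|\le\frac{\sqrt m+t}{\sqrt s}\norm{y}. \]
\end{lemma}
By rotation invariance, the same bound holds on any fixed $m$-dimensional subspace of a larger space.

\begin{lemma}[Sparse subspace embeddings; \citealp{nn,cohen}]\label{lem:embed}
Given $\bC\in\reals^{n\times d}$ and $\xi,\delta\in(0,1/2)$, one can compute in time $\Ot(\xi^{-2}(\nnz(\bC)+n+d^\omega))$ a matrix $\bS\succeq0$ such that $(1-\xi)\bC^\top\bC\preceq\bS\preceq(1+\xi)\bC^\top\bC$ with probability at least $1-\delta$.
\end{lemma}

\subsection{Properties of convex quartic functions}
For $\bP\succeq0$, define
\[ \Psi_\bP(h)\defeq h^\top\bP h+\norm{\bA h}_p^p . \]
Note that $\Psi_\bP(\eta h)\le\eta^2\Psi_\bP(h)$ for $0\le\eta\le1$. Given $\mu\ge1$, we call $\bP$ a \emph{$\mu$-model of $f(\cdot)$ at $x$} if, for all $h\in\reals^d$,
\begin{equation}\label{eq:model}
\mu^{-1}\Psi_\bP(h)\le f(x+h)-f(x)-\nabla f(x)^\top h\le\mu\Psi_\bP(h).
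\end{equation}
The next lemma is the only place where we deal with the cubic term. Proofs omitted from the main text are in Appendix~\ref{app}.

\begin{lemma}[cf.\ \citealp{nesterov}]\label{lem:model}
Let $f(\cdot)$ be convex and of the form \eqref{eq:form}, and let $p=4$. If $\nabla^2f(x)\preceq\bP\preceq2\nabla^2f(x)$, then $\bP$ is a $120$-model of $f(\cdot)$ at $x$.
\end{lemma}

We also need weights under which no row of $\bA$ is much longer than the average.

\begin{lemma}[Lewis weight overestimates; cf.\ \citealp{jls}]\label{lem:lewis}
In time $\Ot(\nnz(\bA)+d^\omega)$ one can compute, with probability at least $1-\delta/2$, a positive probability vector $\pi\in\reals^n$ and a matrix $\bB$ such that
\begin{equation}\label{eq:lewis}
\sum_i\pi_i^{1-2/p}a_ia_i^\top\preceq\bB\preceq2\sum_i\pi_i^{1-2/p}a_ia_i^\top,
\qquad a_i^\top\bB^{-1}a_i\le D\pi_i^{2/p}\quad\text{for all }i,
\end{equation}
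where $D\defeq10d\lceil\frac p2\ln\log_2(4n)\rceil$.
\end{lemma}
We keep this value of $D$ throughout. By H\"older's inequality, \eqref{eq:lewis} implies
\begin{equation}\label{eq:holder}
\norm{h}_\bB^2\le2\norm{\bA h}_p^2 .
\end{equation}

\section{Minimizing structured convex quartics}
In view of \eqref{eq:model}, it will be enough to minimize $\Psi_\bP$ on a hyperplane up to a polylogarithmic factor. After rescaling, this asks for a short vector such that, for each threshold $U$, the rows with residual above $U$ have total weight about $U^{-p}$. A relaxation method that corrects one such row at a time takes about $d$ steps. Implemented directly, each step needs a pass over $\bA$ and a product with a dense inverse.

We avoid both costs by arranging the steps in a binary tree. A call at level $j$ combines at most $2^j$ rows, so it can replace the inverse by a sketch of rank about $2^j$. It also changes no residual by more than $O(2^{j/2})$, so the threshold $2^{j/2}$ has to be tested only once in the call. For $p=4$ this test takes about $2^j$ samples, each of cost $\Ot(d)$. There are about $d/2^j$ calls at level $j$, and so every level costs $\Ot(d^2)$.

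\subsection{The auxiliary problem}
The input consists of nonzero multiples $\ba_1,\dots,\ba_n$ of the rows of $\bA$, a probability vector $\pi$, a vector $g\ne0$, and a matrix $\bM\succ0$ such that
\begin{equation}\label{eq:aux}
\sum_i\pi_i\ba_i\ba_i^\top\preceq\bM,\qquad\ba_i^\top\bM^{-1}\ba_i\le D\quad\text{for all }i.
\end{equation}
A \emph{witness} is a vector $h^*$ with
\begin{equation}\label{eq:witness}
g^\top h^*=1,\qquad\norm{h^*}_\bM^2\le3,\qquad\sum_i\pi_i|\ba_i^\top h^*|^p\le1 .
\end{equation}
Assuming that a witness exists, we look for a vector that satisfies the equality in \eqref{eq:witness} exactly and the inequalities up to logarithmic factors.

Factor $\bM=\bL\bL^\top$ and set
\[
e\defeq\frac{\bL^{-1}g}{\norm{\bL^{-1}g}},\qquad
\bR\defeq(\bI-ee^\top)\bL^{-1},\qquad
\bK\defeq\bR^\top\bR,\qquad
h_0\defeq\frac{\bM^{-1}g}{g^\top\bM^{-1}g}.
\]
Then $\bR g=0$, $\bR\bM\bR^\top\preceq\bI$, and $\bK\preceq\bM^{-1}$. In particular $\norm{\ba_i}_\bK^2\le D$. For a witness $h^*$ we have $g^\top(h^*-h_0)=0$. Hence $h^*-h_0$ is $\bM$-orthogonal to $h_0$, and both vectors have squared $\bM$-norm at most $3$. Moreover $\bL^\top(h_0-h^*)$ is orthogonal to $e$. For every $v$, this gives
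\begin{equation}\label{eq:root}
v^\top(h_0-h^*)=(\bR v)^\top\bL^\top(h_0-h^*)\le\sqrt3\,\norm{v}_\bK\le\tfrac12\norm{v}_\bK^2+\tfrac32 .
\end{equation}

The recursion has levels $j=0,\dots,J$, with parameters
\begin{equation}\label{eq:params}
J\defeq\lceil\log_2(12D)\rceil,\quad
\xi\defeq\frac1{6J},\quad
U_j\defeq2^{j/2},\quad
\gamma_j\defeq\frac{(2-6\xi)^j}{2D},\quad
m_j\defeq\lceil JU_j^{p-2}\rceil .
\end{equation}
Here $J\ge4$ and $12D\le2^J\le24D$. Since $(1-3\xi)^j\ge1-3\xi J=1/2$, we have
\begin{equation}\label{eq:gamma}
\frac{2^j}{4D}\le\gamma_j\le\frac{2^j}{2D},\qquad\text{and in particular}\quad\gamma_J\ge3 .
\end{equation}

For $1\le j\le J$, let $s_j\defeq\lceil256\,\xi^{-2}2^j\ln(2n)\rceil$, and draw $\bGam_j\in\reals^{s_j\times d}$ with independent $N(0,1/s_j)$ entries. Level $j$ replaces $\bK$ by
\[ \bK_j\defeq(\bGam_j\bR)^\top(\bGam_j\bR). \]
Once $\bGam_j\bR$ is stored, a product with $\bK_j$ takes time $O(s_jd)$. The following guarantee covers all sparse combinations of rows at once, so the same sketch can be reused on adaptively chosen vectors.

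\begin{lemma}\label{lem:sketch}
With probability at least $15/16$, the following event $\Ecal$ occurs. For every $1\le j\le J$ we have $\norm{\bGam_j}\le2+\sqrt{d/2^j}$, and
\begin{equation}\label{eq:rip}
|u^\top(\bK_j-\bK)v|\le\xi\norm{u}_\bK\norm{v}_\bK
\end{equation}
whenever $u$ and $v$ lie in the span of a common set of at most $2^j$ rows $\ba_i$.
\end{lemma}

\subsection{Sampling procedure for finding large residuals}
Let $\bC\in\reals^{n\times d}$. On a query $y$ with $\norm{\bC y}^2\le1/2$, the \emph{ideal sampler} for $\bC$ uses fresh randomness to return each index $i$ with probability $(\bC y)_i^2$. With the remaining probability it returns $\bot$. Our queries depend on earlier answers, so we need an implementation that reproduces this distribution over a whole run.

\begin{lemma}\label{lem:sampler}
Given $\bC$ and $Q\ge1$, one can build in time $(\nnz(\bC)+n)\log^{O(1)}(2nQ)$ a randomized data structure $\sample$ that answers a query in time $d\log^{O(1)}(2nQ)$ and has the following property. Consider any procedure that makes at most $Q$ adaptive queries $y$, all with $\norm{\bC y}^2\le1/2$, and sees only the answers. The distribution of its run is within total variation distance $1/16$ of the distribution of its run with the ideal sampler.
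\end{lemma}

We apply the lemma to the matrix with rows $\sqrt{\pi_i/\Lambda}\,\ba_i$, where
\begin{equation}\label{eq:lambda}
\Lambda\defeq512J^2,\qquad Q\defeq\sum_{j=0}^J2^{J-j}m_j .
\end{equation}

\subsection{Analyzing the recursion}
The procedure $\aux(\ba,\pi,\bM,g)$ computes $h_0$ and the matrices $\bGam_j\bR$, builds $\sample$, and calls $\cut(J,h_0)$ (Algorithm~\ref{alg:cut}). If a call at level $0$ halts the recursion with a point, that point is the output of $\aux$. If instead $\cut(J,h_0)$ returns a vector, $\aux$ reports failure.

\begin{algorithm}[h]
\caption{$\cut$}\label{alg:cut}
\begin{algorithmic}
\STATE {\bfseries Input:} level $j\in\{0,\dots,J\}$, point $y\in\reals^d$.
\FOR{$t=1$ {\bfseries to} $m_j$}
\STATE $i\gets\sample(y)$
\IF{$i\ne\bot$ and $|\ba_i^\top y|\ge2U_j$}
\STATE with probability $U_j^2/(\ba_i^\top y)^2$, {\bfseries return} $\mathrm{sign}(\ba_i^\top y)\,\frac{U_j}{D}\,\ba_i$ \hfill(a \emph{hit} on row $i$ at level $j$)
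\ENDIF
\ENDFOR
\IF{$j=0$}
\STATE halt the entire recursion and output $y$
\ENDIF
\STATE $v_1\gets\cut(j-1,\,y)$
\STATE $v_2\gets\cut(j-1,\,y-\bK_jv_1)$
\STATE $w\gets v_1+v_2$
\STATE {\bfseries return} $w$ if $w^\top\bK_jw\le5\gamma_j$, and $w/2$ otherwise
\end{algorithmic}
\end{algorithm}

For the analysis, fix a witness $h^*$. A row with a large residual at $y$ may have a large residual at $h^*$ too, and correcting it may then be a mistake. To account for this, we define the \emph{loss} of a hit on row $i$ at level $j$ as
\[ U_j^{2-p}|\ba_i^\top h^*|^p/D . \]
The next two lemmas assume $\Ecal$ and hold whatever the sampler answers. The first says that a returned vector separates $y$ from $h^*$, up to the losses, with a margin that almost doubles from one level to the next.

\begin{lemma}\label{lem:invariant}
Suppose that $\Ecal$ holds and $\cut(j,y)$ returns $v$. Let $\Lcal$ be the total loss of the hits made by this call and its descendants. Then $v$ lies in the span of at most $2^j$ rows, $\norm{v}_\bK^2\le6\gamma_j$, and
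\begin{equation}\label{eq:invariant}
v^\top(y-h^*)+\Lcal\ge\gamma_j+\tfrac12\norm{v}_\bK^2 .
\end{equation}
\end{lemma}
\begin{proof}
We use induction on $j$. Suppose first that the call returns through a hit on row $i$, which is the only possibility when $j=0$. Then $\norm{v}_\bK^2\le U_j^2/D\le4\gamma_j$. Since $|u|\le U_j+U_j^{1-p}|u|^p$ for every real $u$,
\[
v^\top(y-h^*)\ge\frac{U_j}{D}\big(2U_j-|\ba_i^\top h^*|\big)\ge\frac{U_j^2}{D}-\Lcal .
\]
By \eqref{eq:gamma}, $U_j^2/D\ge\gamma_j+\frac12\norm{v}_\bK^2$, and \eqref{eq:invariant} follows.

Otherwise both recursive calls return. Their vectors $v_1,v_2$ lie in the span of a common set of at most $2^j$ rows, and $\norm{v_1}_\bK^2,\norm{v_2}_\bK^2\le6\gamma_{j-1}$. Adding \eqref{eq:invariant} for the two calls and using \eqref{eq:rip}, we obtain
\begin{align}
w^\top(y-h^*)+\Lcal
&\ge2\gamma_{j-1}+\tfrac12\norm{v_1}_\bK^2+\tfrac12\norm{v_2}_\bK^2+v_2^\top\bK_jv_1\nonumber\\
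&=2\gamma_{j-1}+\tfrac12\norm{w}_\bK^2+v_2^\top(\bK_j-\bK)v_1\nonumber\\
&\ge(2-6\xi)\gamma_{j-1}+\tfrac12\norm{w}_\bK^2=\gamma_j+\tfrac12\norm{w}_\bK^2 .\label{eq:merge}
\end{align}
If $w^\top\bK_jw\le5\gamma_j$, then $\norm{w}_\bK^2\le5\gamma_j/(1-\xi)\le6\gamma_j$, and $v=w$ has the stated properties. If not, then $\norm{w}_\bK^2\ge5\gamma_j/(1+\xi)\ge4\gamma_j$ and $v=w/2$. The triangle inequality gives $\norm{v}_\bK^2\le6\gamma_{j-1}\le6\gamma_j$. Halving \eqref{eq:merge} and using $\Lcal\ge0$,
\[
v^\top(y-h^*)+\Lcal\ge\tfrac12\gamma_j+\tfrac14\norm{w}_\bK^2
=\tfrac12\gamma_j+\tfrac18\norm{w}_\bK^2+\tfrac12\norm{v}_\bK^2\ge\gamma_j+\tfrac12\norm{v}_\bK^2 .\qedhere
\]
\end{proof}

The second lemma controls the points that are visited. A sketched step can be much longer than the exact step, but its $\bM$-norm is bounded by a constant, and it changes each residual only slightly.

\begin{lemma}\label{lem:points}
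Suppose that $\Ecal$ holds. Every call $\cut(j,y)$ made by $\aux$ has $g^\top y=1$ and $\norm{y}_\bM\le16J$. If $\cut(j',y')$ is a descendant of that call, then $|\ba_i^\top(y'-y)|\le6U_j$ for all $i$.
\end{lemma}
\begin{proof}
The difference $y-y'$ is a sum of steps $\bK_lv$, at most one for each $1\le l\le j$, where $v$ was returned at level $l-1$. The same is true of $h_0-y$, with $1\le l\le J$. Every step is orthogonal to $g$ because $\bR g=0$, and so $g^\top y=1$.

By Lemma~\ref{lem:invariant} and \eqref{eq:gamma}, $\norm{v}_\bK^2\le\frac32\cdot2^l/D$. The vectors $v$ and $\ba_i$ lie in the span of $2^{l-1}+1\le2^l$ rows, so \eqref{eq:rip} gives
\[ |\ba_i^\top\bK_lv|\le(1+\xi)\sqrt D\,\norm{v}_\bK\le\tfrac32U_l . \]
Summing over $l\le j$ gives at most $\frac32U_j/(1-2^{-1/2})\le6U_j$.

Next, $\bR\bM\bR^\top\preceq\bI$ and $\norm{\bGam_l\bR v}^2\le(1+\xi)\norm{v}_\bK^2\le\frac74\cdot2^l/D$. Using $2^l\le24D$ and $d\le D$,
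\[
\norm{\bK_lv}_\bM\le\norm{\bGam_l}\,\norm{\bGam_l\bR v}
\le\Big(2+\sqrt{d/2^l}\Big)\sqrt{\tfrac74\cdot2^l/D}\le\sqrt{\tfrac74}\,\big(2\sqrt{24}+1\big)\le15 .
\]
Therefore $\norm{y}_\bM\le\sqrt3+15J\le16J$.
\end{proof}

\begin{theorem}\label{thm:aux}
$\aux$ runs in time $\Ot(\nnz(\bA)+d^\omega+d^{p/2})$. If \eqref{eq:aux} holds and a witness exists, then with probability at least $3/4$ it outputs a vector $h$ with
\[
g^\top h=1,\qquad\norm{h}_\bM^2+\sum_i\pi_i|\ba_i^\top h|^p\le\kappa\defeq2^{11}\,12^pJ^3 .
\]
\end{theorem}
\begin{proof}
\emph{Running time.} Since $s_j=\Ot(d)$, computing $h_0$, $\bR$ and all the matrices $\bGam_j\bR$ takes time $\Ot(d^\omega)$. Building $\sample$ takes time $\Ot(\nnz(\bA))$. There are at most $2^{J-j}$ calls at level $j$, and each spends time $\Ot(d(2^j+m_j))$ outside its recursive calls. In total the recursion makes at most $Q$ queries and takes time
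\[
\Ot\Big(d\sum_{j=0}^J2^{J-j}\big(2^j+2^{j(p-2)/2}\big)\Big)=\Ot(d^2+d^{p/2}).
\]

\emph{Passing to the ideal sampler.} Fix sketches for which $\Ecal$ holds. By \eqref{eq:aux} and Lemma~\ref{lem:points}, every query satisfies $\sum_i\pi_i(\ba_i^\top y)^2/\Lambda\le(16J)^2/\Lambda=1/2$. By Lemma~\ref{lem:sampler}, we may assume that the sampler is ideal, at a cost of $1/16$ in probability. Put
\[ S_j(y)\defeq\{i:|\ba_i^\top y|\ge2U_j\}. \]
Conditionally on the past, one iteration of the loop in $\cut(j,y)$ hits row $i$ with probability $\pi_iU_j^2/\Lambda$ if $i\in S_j(y)$, and with probability zero otherwise.

\emph{The recursion halts with a point.} By \eqref{eq:witness}, the conditional expected loss of one iteration at level $j$ is at most $U_j^{4-p}/(\Lambda D)$. Since $m_j\le2JU_j^{p-2}$, the total loss $\Lcal$ of the run satisfies
\[
\mathbb E\,\Lcal\le\sum_{j=0}^J2^{J-j}m_j\frac{U_j^{4-p}}{\Lambda D}\le\frac{2J(J+1)2^J}{\Lambda D}\le\frac{2^J}{128D}.
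\]
If $\cut(J,h_0)$ returns a vector, then \eqref{eq:invariant}, \eqref{eq:root} and \eqref{eq:gamma} give $\Lcal\ge\gamma_J-\frac32\ge\frac12\gamma_J\ge2^J/(8D)$. By Markov's inequality this has probability at most $1/16$.

\emph{No call misses a heavy set.} Let $\tau_j\defeq2^{10}J^2U_j^{-p}$. Conditionally on the past, a call $\cut(j,y)$ with $\pi(S_j(y))>\tau_j$ finishes its loop without a hit with probability at most $\exp(-m_j\tau_jU_j^2/\Lambda)\le e^{-2J}$. There are fewer than $2^{J+1}$ calls, so the probability that this ever happens is at most $2^{J+1}e^{-2J}\le1/16$.

\emph{Quality of the output.} We have excluded four events of probability at most $1/16$ each. Outside them, the recursion halts at level $0$ with a point $h$. The path from the root to this last call contains one call $\cut(j,y_j)$ at each level. Each of these calls finished its loop without a hit, so $\pi(S_j(y_j))\le\tau_j$. By Lemma~\ref{lem:points}, $|\ba_i^\top h|\ge8U_j$ implies $i\in S_j(y_j)$. Hence
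\[ \pi\big(\{i:|\ba_i^\top h|\ge8U_j\}\big)\le\tau_j\qquad(0\le j\le J). \]
Also $|\ba_i^\top h|\le|\ba_i^\top h_0|+6U_J\le\sqrt{3D}+6U_J<8U_J$ for all $i$. Grouping the rows by the size of their residuals,
\[
\sum_i\pi_i|\ba_i^\top h|^p\le8^p+\sum_{j=0}^{J-1}(8U_{j+1})^p\tau_j\le8^p+2^{10}\,12^pJ^3 .
\]
Lemma~\ref{lem:points} gives $g^\top h=1$ and $\norm{h}_\bM^2\le256J^2$, and the sum of the two bounds is at most $\kappa$.
\end{proof}

\section{Main results}
It remains to place $\aux$ inside a refinement loop, which is done in Algorithm~\ref{alg:main}. Each phase halves an upper bound on the optimality gap. Each trial within a phase uses fresh randomness.

\begin{algorithm}[h]
\caption{$\sketchq$}\label{alg:main}
\begin{algorithmic}
\STATE {\bfseries Input:} $f(\cdot)$, $\bA$, $p$, $\mu$, $\Zcal$, $\eps$, $\delta$.
\STATE Compute $\pi$ and $\bB$ by Lemma~\ref{lem:lewis}.
\STATE $x\gets0$, \quad $N\gets\lceil\log_2(\Zcal/\eps)\rceil$, \quad $m\gets\lceil16\mu^2\kappa+8\ln(2N/\delta)\rceil$, \quad $\eta\gets1/(2\mu\kappa)$
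\FOR{$k=1$ {\bfseries to} $N$}
\STATE $\nu\gets2^{-k}\Zcal/\mu$, \quad $\ba_i\gets(\nu\pi_i)^{-1/p}a_i$ for all $i$
\FOR{$t=1$ {\bfseries to} $m$}
\STATE If $\nabla f(x)=0$, {\bfseries return} $x$.
\STATE Compute a $\mu$-model $\bP$ of $f(\cdot)$ at $x$.
\STATE $\bM\gets\bP/\nu+\bB/\nu^{2/p}$, \quad $g\gets-\nabla f(x)/\nu$
\STATE If $\aux(\ba,\pi,\bM,g)$ outputs $h$ and $f(x+\eta h)<f(x)$, set $x\gets x+\eta h$.
\ENDFOR
\ENDFOR
\RETURN $x$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:general}
Let $p\ge2$ and $\mu\ge1$ be fixed, and let $f(\cdot)$ be differentiable with minimizer $x^*$. Suppose that, for any $x$, time $\Tcal$ suffices to compute $f(x)$, $\nabla f(x)$ and, with probability at least $15/16$, a $\mu$-model of $f(\cdot)$ at $x$. Let $\Zcal$, $\eps$ and $\delta$ be as in Theorem~\ref{thm:main}. Then $\sketchq$ returns with probability at least $1-\delta$ a point $x$ with $f(x)-f(x^*)\le\eps$, in time
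\[ \Ot\big((\Tcal+\nnz(\bA)+d^\omega+d^{p/2})\log(\Zcal/\eps)\big). \]
\end{theorem}
\begin{proof}
There are at most $Nm$ trials and $m=\Ot(1)$, so the time bound follows from Lemma~\ref{lem:lewis} and Theorem~\ref{thm:aux}. Assume from now on that \eqref{eq:lewis} holds, which fails with probability at most $\delta/2$.

Consider a trial in which $f(x)-f(x^*)>\mu\nu$ and $\bP$ is a $\mu$-model. Condition \eqref{eq:aux} follows from \eqref{eq:lewis}, because $\bM\succeq\bB/\nu^{2/p}$. To find a witness, put $z\defeq x^*-x$ and $\beta\defeq-\nabla f(x)^\top z$. The lower bound in \eqref{eq:model} gives
\[ \beta\ge f(x)-f(x^*)+\Psi_\bP(z)/\mu , \]
so $\beta\ge\mu\nu$ and $\Psi_\bP(z)\le\mu\beta$. The vector $h^*\defeq\nu z/\beta$ therefore has $g^\top h^*=1$ and $\Psi_\bP(h^*)\le(\nu/\beta)^2\mu\beta\le\nu$. Thus $\sum_i\pi_i|\ba_i^\top h^*|^p=\norm{\bA h^*}_p^p/\nu\le1$, and \eqref{eq:holder} gives $\norm{h^*}_\bM^2\le1+2$. So $h^*$ is a witness.

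By Theorem~\ref{thm:aux}, with probability at least $3/4$ we obtain $h$ with $\nabla f(x)^\top h=-\nu$ and $\Psi_\bP(h)\le\kappa\nu$. The upper bound in \eqref{eq:model} then gives
\[ f(x+\eta h)\le f(x)-\eta\nu+\mu\eta^2\kappa\nu=f(x)-\frac{\nu}{4\mu\kappa}. \]

Call a trial \emph{successful} if it achieves this decrease, or if the gap is already at most $\mu\nu$. Conditionally on the past, each trial is successful with probability at least $\frac{15}{16}\cdot\frac34>\frac12$. By Hoeffding's inequality, a phase has at least $m/4\ge4\mu^2\kappa$ successful trials, except with probability $e^{-m/8}\le\delta/(2N)$. The value $f(x)$ never increases. Hence, if such a phase starts with gap at most $2^{1-k}\Zcal=2\mu\nu$, it ends with gap at most $\mu\nu=2^{-k}\Zcal$. Induction and a union bound over the $N$ phases complete the proof. An early return is also correct, since \eqref{eq:model} shows that a stationary point is a minimizer.
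\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:model}, Theorem~\ref{thm:general} applies with $p=4$, $\mu=120$ and $\Tcal=O(\GO+\HO)$. In this case $d^{p/2}=d^2\le d^\omega$.
\end{proof}

An explicit choice of $\Zcal$ is always available. Lemma~\ref{lem:model} gives $f(h)-f(0)\ge c^\top h+\norm{\bA h}^4/(120n)$, and minimizing the right side shows that $f(0)-f(x^*)\le3n^{1/3}\norm{c}_{(\bA^\top\bA)^{-1}}^{4/3}$.

The Hessian can be costly to approximate only when the lower-order terms nearly cancel the curvature of the quartic term. Without such cancellation, the whole method runs in input-sparsity time.

\begin{corollary}\label{cor:slack}
Let $f(x)=q(x)+\frac1{24}\norm{\bA x-b}_4^4$, where $b\in\reals^n$ and $q(\cdot)$ is a polynomial of degree at most three with $\nnz(q)$ monomials. Suppose that $q(x)+\frac{1-\theta}{24}\norm{\bA x-b}_4^4$ is convex for a given $\theta\in(0,1]$. Then the guarantee of Theorem~\ref{thm:main} is achieved in time
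\[ \Ot\big(\big(\nnz(q)+\theta^{-2}(\nnz(\bA)+d^\omega)\big)\log(\Zcal/\eps)\big). \]
One may take $\theta=1$ for $\ell_4$-regression, and for every convex function \eqref{eq:form} with $\bT=0$.
\end{corollary}
\begin{proof}
Up to an additive constant, $f(\cdot)$ is a convex function of the form \eqref{eq:form}. With $\bC\defeq\diag(\bA x-b)\bA/\sqrt2$, the hypothesis gives $\nabla^2f(x)=\nabla^2q(x)+\bC^\top\bC\succeq\theta\bC^\top\bC$. Let $\bS$ be given by Lemma~\ref{lem:embed} with accuracy $\theta/3$. Then $\nabla^2q(x)+\bS$ lies between $\frac23\nabla^2f(x)$ and $\frac43\nabla^2f(x)$. By Lemma~\ref{lem:model}, $\frac32(\nabla^2q(x)+\bS)$ is a $120$-model, and Theorem~\ref{thm:general} applies. If $\bT=0$ in \eqref{eq:form}, then $q(\cdot)$ is a quadratic with Hessian $\nabla^2f(0)\succeq0$, and so it is convex.
\end{proof}

\begin{corollary}\label{cor:lp}
Fix $p\ge2$. Given $\bA\in\reals^{n\times d}$ with $\bA^\top\bA\succ0$, $b\in\reals^n$ and $\eps,\delta\in(0,1/2)$, one can find with probability at least $1-\delta$ a point $x$ with
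\[ \norm{\bA x-b}_p^p\le(1+\eps)\min_z\norm{\bA z-b}_p^p \]
in time $\Ot((\nnz(\bA)+d^\omega+d^{p/2})\log(1/\eps))$, where $\Ot$ hides powers of $\log(n/\delta)$ and $\log\log(4/\eps)$. For $2\le p\le4$ this is the bound \eqref{eq:l4}.
\end{corollary}
\begin{proof}
Let $f(x)=\norm{\bA x-b}_p^p$. For all real $u$ and $t$, \citet[Lemma B.1]{aps} show that
\[
\tfrac p8|u|^{p-2}t^2+2^{-p-1}|t|^p\le|u+t|^p-|u|^p-p|u|^{p-2}ut\le2p^2|u|^{p-2}t^2+p^p|t|^p .
\]
Put $\bC\defeq\diag(|\bA x-b|)^{(p-2)/2}\bA$. Any $\bP$ with $\bC^\top\bC\preceq\bP\preceq2\bC^\top\bC$ is then a $2p^p$-model at $x$, and Lemma~\ref{lem:embed} gives $\Tcal=\Ot(\nnz(\bA)+d^\omega)$.

For the starting point, apply Lemma~\ref{lem:embed} with accuracy $1/3$ to the matrix $[\bA\ \ b]$, and minimize the resulting quadratic form over vectors $(z,-1)$. This yields $x_0$ with $\norm{\bA x_0-b}^2\le2\min_z\norm{\bA z-b}^2$, and hence $f(x_0)\le(2n)^{p/2}f(x^*)$. If $f(x_0)=0$ we are done. Otherwise move the origin to $x_0$ and apply Theorem~\ref{thm:general} with $\Zcal=f(x_0)$ and additive error $\eps\Zcal/(2n)^{p/2}$. Each of the two stages is run with failure probability $\delta/2$.
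\end{proof}

Finally, we show that the class \eqref{eq:form} contains the problem of solving its own Newton systems. Their matrices have the form $\bS+\bC^\top\bC$, where $\bS$ comes from $\bG$ and $\bT$ and need not be positive semidefinite.

\begin{theorem}\label{thm:reduction}
Let $\bE=\bS+\bC^\top\bC$, with $\bS\in\reals^{d\times d}$ symmetric and $\bC\in\reals^{n\times d}$. Suppose the data are scaled so that $\bC^\top\bC\preceq\bI$ and $\lambda\bI\preceq\bE\preceq\bI$ for a given $\lambda>0$, and let $r\in\reals^d$ be a unit vector. In time $O(\nnz(\bS)+\nnz(\bC)+n+d)$ one can write down a structured convex quartic in $d+1$ variables, a bound $\Zcal$ on its initial gap, and an accuracy $\eps$ with $\Zcal/\eps=O((n+d)\lambda^{-3})$, such that any $\eps$-optimal point yields, by rescaling its first $d$ coordinates, a vector $\hat y$ with
\[ \norm{\hat y-\bE^{-1}r}_\bE\le\tfrac12\norm{\bE^{-1}r}_\bE . \]
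\end{theorem}
Repeating this on the normalized residual, $k$ minimizations solve $\bE y=r$ to relative error $2^{-k}$.

\section{Conclusion}
Up to logarithmic factors, a structured convex quartic can be minimized in the time of one Newton step computed by inversion, and $\ell_4$-regression obeys the same bound as least squares. The exponent $p=4$ is the largest for which the tests in our recursion cost no more than its steps. We do not know whether the term $d^{p/2}$ in Corollary~\ref{cor:lp} can be removed for larger $p$. It is also open whether Theorem~\ref{thm:main} extends to convex quartics given only as a list of monomials, where there are no rows to sample.

\appendix
\section{Proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:model}}
\begin{proof}
Fix $h$, and put $\alpha\defeq h^\top\nabla^2f(x)h$, $\beta\defeq\nabla^3f(x)[h]^3$ and $\chi\defeq\norm{\bA h}_4^4$. The second derivative of $t\mapsto f(x+th)$ is $\alpha+\beta t+\chi t^2/2$, and it is nonnegative. Taking $t=\pm2/5$ gives $|\beta|\le\frac52\alpha+\frac15\chi$. By Taylor's formula,
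\[ f(x+h)-f(x)-\nabla f(x)^\top h=\frac\alpha2+\frac\beta6+\frac\chi{24}, \]
which therefore lies between $\alpha/12+\chi/120$ and $\alpha+\chi$. Since $\alpha\le h^\top\bP h\le2\alpha$, this proves \eqref{eq:model} with $\mu=120$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lewis}}
\begin{proof}
For a positive vector $w\in\reals^n$, let $\bC_w$ have rows $w_i^{1/2-1/p}a_i$. Its leverage scores
\[ \sigma_i(w)\defeq w_i^{1-2/p}a_i^\top(\bC_w^\top\bC_w)^{-1}a_i \]
lie in $(0,1]$, sum to $d$, and do not change when $w$ is scaled.

They can be estimated as follows. Apply Lemma~\ref{lem:embed} to $\bC_w$ with accuracy $1/3$, and factor the result as $\bL\bL^\top$. Let $\bGam$ be a Gaussian matrix as in Lemma~\ref{lem:gauss}, with logarithmically many rows. With high probability it preserves the squared norm of every $\bL^{-1}a_i$ within a factor $1\pm1/3$. Then $\tilde\sigma_i\defeq2w_i^{1-2/p}\norm{\bGam\bL^{-1}a_i}^2$ satisfies $\sigma_i(w)\le\tilde\sigma_i\le4\sigma_i(w)$. If $\bGam\bL^{-1}$ is computed first, all the estimates take time $\Ot(\nnz(\bA)+d^\omega)$.

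Start from $w_i=1/n$ and perform the update $w\gets w+\tilde\sigma$ for $t\defeq\lceil\frac p2\ln\log_2(4n)\rceil$ rounds, each with failure probability $\delta/(2t)$. Let
\[ \rho_i(w)\defeq\sigma_i(w)/w_i=w_i^{-2/p}a_i^\top(\bC_w^\top\bC_w)^{-1}a_i . \]
If $w'$ is the update of $w$, then $w'\ge w$ and $w_i'\ge\rho_i(w)w_i$. Hence $\bC_{w'}^\top\bC_{w'}\succeq\bC_w^\top\bC_w$ and
\[ \rho_i(w')\le(w_i/w_i')^{2/p}\rho_i(w)\le\rho_i(w)^{1-2/p}. \]
Initially $\rho_i\le n$, so at the end $\rho_i(w)\le n^{(1-2/p)^t}\le2$. Also $\norm{w}_1\le1+4dt\le5dt$. For $\pi\defeq w/\norm{w}_1$ we get $\rho_i(\pi)=\norm{w}_1\rho_i(w)\le D$. One more use of Lemma~\ref{lem:embed}, with its failure probability counted in the last round, gives $\bB$ with $\bC_\pi^\top\bC_\pi\preceq\bB\preceq2\bC_\pi^\top\bC_\pi$. This proves \eqref{eq:lewis}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sketch}}
\begin{proof}
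Fix $j$ and let $t\defeq4\sqrt{2^j\ln(2n)}$, so that $\sqrt{2^j}\le t/3$ and $\sqrt{s_j}\ge4t/\xi$. There are at most $n^{2^j}$ subspaces spanned by a nonempty set of at most $2^j$ of the vectors $\bR\ba_i$. Apply Lemma~\ref{lem:gauss} to each of them and to $\reals^d$. The probability that any of these applications fails is at most
\[ 2(n^{2^j}+1)(2n)^{-8\cdot2^j}\le4\cdot2^{-8\cdot2^j}, \]
and the sum of these bounds over $j\ge1$ is less than $1/16$.

Suppose none fails. The application to $\reals^d$ gives $\norm{\bGam_j}\le1+(\sqrt d+t)/\sqrt{s_j}\le2+\sqrt{d/2^j}$. On each of the other subspaces, $\bGam_j$ preserves norms within a factor $1\pm\xi/3$, and hence squared norms within a factor $1\pm\xi$. The symmetric form $\bGam_j^\top\bGam_j-\bI$, restricted to such a subspace, thus has operator norm at most $\xi$. Evaluating it on $\bR u$ and $\bR v$ gives \eqref{eq:rip}.
\end{proof}

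\subsection{Proof of Lemma~\ref{lem:sampler}}
\begin{proof}
\emph{Construction.} Pad $\bC$ with zero rows so that it has $2^k\le2n$ rows, with $k\ge1$, and place the rows $\bC_i$ at the leaves of a complete binary tree. Identify a node with the set $I$ of leaves below it. Draw independent vectors $\phi_i\in\reals^s$ with independent $N(0,1/s)$ entries, where $s=O(k^2\log(2nQ))$. At node $I$ store
\[ \bS_I\defeq\sum_{i\in I}\phi_i\bC_i\in\reals^{s\times d}, \]
as a sorted list of the columns in which some row of $I$ is nonzero. The lists on one level of the tree contain at most $\nnz(\bC)$ columns in total, and each list is obtained by merging those of the two children. This gives the stated preprocessing time. A product $\bS_Iy$ takes time $O(sd)$.

\emph{Queries.} Given $y$, walk down from the root, choosing a child $I$ with probability proportional to $\norm{\bS_Iy}^2$. Return $\bot$ if both values are zero. On reaching leaf $i$, let $q_i$ be the product of the probabilities of the choices made. Return $i$ with probability $\min\{1,(\bC y)_i^2/q_i\}$, and $\bot$ otherwise. The query takes time $O(ksd)$.

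\emph{A fixed query.} Call $y$ \emph{good} if, at every node, $\norm{\bS_Iy}^2$ is within a factor $1\pm\frac1{4k}$ of $\sum_{i\in I}(\bC y)_i^2$. By Lemma~\ref{lem:gauss} with $m=1$ and a union bound over the nodes, a fixed $y$ is good with probability at least $1-1/(16Q)$. Suppose that $y$ is good and $\norm{\bC y}^2\le1/2$. If $(\bC y)_i\ne0$, the probability $q_i$ of reaching leaf $i$ satisfies
\[
q_i\ge\Big(\frac{1-1/(4k)}{1+1/(4k)}\Big)^k\frac{(\bC y)_i^2}{\norm{\bC y}^2}
\ge\Big(1-\frac1{2k}\Big)^k\cdot2(\bC y)_i^2\ge(\bC y)_i^2 .
\]
Thus every index $i$ is returned with probability exactly $(\bC y)_i^2$.

\emph{Adaptive queries.} Conditionally on the vectors $\phi_i$, the real and ideal samplers answer a good query with the same distribution. We can therefore couple the two runs so that they agree until the first query that is not good, and so that the ideal run is independent of the $\phi_i$. By this independence, the probability that the ideal run makes a query that is not good is at most $Q\cdot1/(16Q)$. Otherwise the two runs coincide.
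\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduction}}
\begin{proof}
Append the rows of $\sqrt8\,\bI$ to $\bC$, and replace $\bS$ by $\bS-8\bI$. This does not change $\bE$. The matrix $\bC$ now has $k\defeq n+d$ rows, and $8\bE\preceq\bC^\top\bC\preceq(9/\lambda)\bE$. Let $\eta\defeq\lambda^{3/2}/14$. For $(y,t)\in\reals^d\times\reals$ write $s\defeq t-1$, and define
\[
F(y,t)\defeq\frac k3s^4+\frac{s^2}2\norm{\bC y}^2+\frac1{12}\norm{\bC y}_4^4+\frac{1+2s}2\,y^\top\bE y-\eta r^\top y .
\]

\emph{Structure.} Since $s^2+1+2s=t^2$, we can rewrite this as
\begin{align*}
F(y,t)={}&\frac1{24}\Big(6kt^4+\sum_{i=1}^k\big[(t+(\bC y)_i)^4+(t-(\bC y)_i)^4\big]\Big)\\
&+\frac k3\big((t-1)^4-t^4\big)+\frac{2t-1}2\,y^\top\bS y-\eta r^\top y .
\end{align*}
So $F-k/3$ has the form \eqref{eq:form} and the stated size. The matrix of its quartic term has full column rank because $\bC$ does.

\emph{Convexity.} The second derivative of $F$ at $(y,t)$ in the direction $(v,\sigma)$ is
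\[
\sum_{i=1}^k\big(2s\sigma+(\bC y)_i(\bC v)_i\big)^2+s^2\norm{\bC v}^2+\sigma^2\norm{\bC y}^2+(1+2s)\norm{v}_\bE^2+4\sigma y^\top\bE v .
\]
Using $\bC^\top\bC\succeq8\bE$ and $8s^2+2s+1\ge7/8$, this is at least
\[
\tfrac78\norm{v}_\bE^2+4\sigma y^\top\bE v+8\sigma^2\norm{y}_\bE^2\ge\tfrac12\norm{v+4\sigma y}_\bE^2\ge0 .
\]

\emph{Accuracy.} Let $y^\circ\defeq\eta\bE^{-1}r$ and $V\defeq\norm{y^\circ}_\bE^2$, so that $\eta^2\le V\le\eta^2/\lambda=\lambda^2/196$. The two inequalities used for convexity also give
\begin{equation}\label{eq:Flower}
F(y,t)\ge\tfrac7{16}\norm{y}_\bE^2-\eta r^\top y=\tfrac47\norm{\tfrac78y-y^\circ}_\bE^2-\tfrac47V .
\end{equation}
On the other hand,
\[
F(y^\circ,1)=-\frac V2+\frac1{12}\norm{\bC y^\circ}_4^4\le-\frac V2+\frac{81V^2}{12\lambda^2}\le-\frac V2+\frac V{28}.
\]
Take $\eps\defeq\eta^2/28\le V/28$. An $\eps$-optimal point $(y,t)$ has $F(y,t)\le-\frac37V$, and \eqref{eq:Flower} gives $\norm{\frac78y-y^\circ}_\bE^2\le V/4$. Hence $\hat y\defeq7y/(8\eta)$ has the required accuracy. Finally, $F(0,0)=k/3$, so by \eqref{eq:Flower} we may take $\Zcal\defeq k/3+1$.
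\end{proof}

\end{document}
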